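\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter{\n}{\lVert}{\rVert}

\title[Collinear triples and weak polynomial Freiman--Ruzsa]{Collinear triples, algebraic dependence, and a weak polynomial Freiman--Ruzsa theorem without a group}
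\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $N$ subspaces of bounded dimension in characteristic zero, together with $\delta N^2$ triples of them, such that any two members of a triple determine the third and contain it in their sum. We prove that $\delta^{O(1)}N^2$ of these triples lie in one subspace of dimension $O(\log(1/\delta))$. This dimension bound has the optimal order, and the theorem contains the weak polynomial Freiman--Ruzsa theorem over $\mathbb{Z}$ as a special case. We deduce that every $\delta$-Sylvester--Gallai configuration is covered by $\delta^{-O(1)}$ flats of dimension $O(\log(1/\delta))$. We also obtain an exponential form of Freiman's lemma for the directions seen from a few points, and a logarithmic bound on transcendence degree that holds for arbitrary algebraic operations. The proof uses Gaussian channels and makes no use of characteristic two.
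\end{abstract}

\maketitle

\section{Introduction}

A recurring principle in additive combinatorics is that many linear relations force a set to have low dimension. Its simplest instance is Freiman's lemma, by which a finite set $A\subset\R^n$ with $|A+A|\leq K|A|$ has affine dimension $O(K)$. Mudgal, Schildkraut and Zakharov \cite{MSZ} recently gave an analytic strengthening of this lemma: a set of dimension $d$ has $\gg d$ translates, by its own elements, whose additive energy is minimal up to a constant factor.

The bound $O(K)$ is attained by a union of parallel arithmetic progressions, but it can be improved exponentially by passing to a large subset. The \emph{weak polynomial Freiman--Ruzsa theorem} of Gowers, Green, Manners and Tao \cite{GGMT} states that, for $K\geq2$, there is a flat (that is, an affine subspace) $F$ with
\begin{equation}\label{eq:pfr}
\dim F\ll\log K\qquad\text{and}\qquad |A\cap F|\geq K^{-O(1)}|A|.
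\end{equation}
Its proof reduces the problem modulo $2$, following Green, Manners and Tao \cite{GMT}, and then applies the resolution of Marton's conjecture in $\mathbb{F}_2^n$. The group law is used at every stage.

Freiman's lemma, on the other hand, has counterparts in which there is no group. Call a line \emph{special} for a set $P$ of $N$ points in $\CC^n$ if it contains at least three points of $P$. Suppose that every point of $P$ is joined to at least $\delta N$ others by special lines. Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY} showed that $P$ then has dimension $O(\delta^{-2})$, and Dvir, Saraf and Wigderson \cite{DSW} obtained the sharp bound $O(\delta^{-1})$. If one only knows that $\delta N^2$ pairs lie on special lines, then \cite{DSW} provides a flat of dimension $O(\delta^{-1})$ containing $\gg\delta N$ points. The same paper derives a version of Freiman's lemma in which the midpoint of two points is replaced by an arbitrary third point on their line. Dvir and Hu \cite{DH} extended the theory from points to $k$-dimensional subspaces, and Dvir, Garg, Oliveira and Solymosi \cite{DGOS} proved the bound $O(k/\delta)$ in that setting.

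All of these dimension bounds are polynomial in $1/\delta$, as in Freiman's lemma. Our main result shows that the logarithmic bound \eqref{eq:pfr} also holds without a group. Call a set $\Omega\subseteq[N]^3$ \emph{Latin} if any two coordinates of a member of $\Omega$ determine the third.

\begin{theorem}\label{thm:main}
Let $k,N\in\N$, let $0<\delta\leq1/2$, and let $\Omega\subseteq[N]^3$ be Latin with $|\Omega|\geq\delta N^2$. For $i\in[3]$ and $a\in[N]$, let $V_i(a)$ be a subspace of dimension at most $k$ in a vector space over a field of characteristic zero. Suppose that
\begin{equation}\label{eq:hyp}
V_1(a_1)+V_2(a_2)=V_1(a_1)+V_3(a_3)=V_2(a_2)+V_3(a_3)
\end{equation}
for every $(a_1,a_2,a_3)\in\Omega$. Then some subspace of dimension $O_k(\log(1/\delta))$ contains $V_1(a_1)$, $V_2(a_2)$ and $V_3(a_3)$ for at least $\delta^{O_k(1)}N^2$ triples in $\Omega$.
\end{theorem}

The coefficients of the linear relations in \eqref{eq:hyp} may vary arbitrarily from triple to triple, and the subspaces may intersect or coincide. The case $k=1$ gives a structure theorem for sets with many collinear triples.

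\begin{corollary}\label{cor:sg}
Let $P$ be a set of $N$ points in $\CC^n$ and let $0<\delta\leq1/2$.
\begin{enumerate}[\rm(i)]
\item If at least $\delta N^2$ ordered pairs of distinct points of $P$ lie on special lines, then some flat of dimension $O(\log(1/\delta))$ contains at least $\delta^{O(1)}N$ points of $P$.
\item If every point of $P$ is joined to at least $\delta N$ others by special lines, then $P$ is covered by $\delta^{-O(1)}$ flats of dimension $O(\log(1/\delta))$.
\end{enumerate}
\end{corollary}

For example, suppose that no $d$-dimensional flat contains more than $e^{-d}N$ points of $P$. Then the proportion of pairs on special lines is $O(e^{-cd})$ for an absolute constant $c>0$. The results of \cite{DSW} give $O(1/d)$.

We next return to the question, studied in \cite{MSZ}, of detecting expansion with few translates. Our version counts only the \emph{directions} of the differences $a-s$.

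\begin{corollary}\label{cor:dir}
Let $A\subset\CC^n$ be finite and let $K\geq2$ be an integer. Either $A$ is covered by $K^{O(1)}$ flats of dimension $O(\log K)$, or there is a set $S\subseteq A$ with $|S|=K$ such that the lines joining $S$ to $A$ have at least $|A||S|/2$ distinct directions.
\end{corollary}

Alon and Pinchasi \cite{AP} proved that a $d$-dimensional set of $N$ real points determines $\gg dN$ directions, which is Freiman's lemma for directions. Corollary~\ref{cor:dir} is the corresponding analogue of \eqref{eq:pfr}. It also implies \eqref{eq:pfr}, because a set with $|A+A|\leq K|A|$ determines at most $|A-A|\leq K^2|A|$ directions.

Allowing $k>1$ lets us treat non-linear and non-commutative operations, by passing to differentials.

\begin{corollary}\label{cor:alg}
Let $\mathbb{F}$ be a field of characteristic zero.
\begin{enumerate}[\rm(i)]
\item Let $k,N,\delta,\Omega$ be as in Theorem~\ref{thm:main}, and let $x_1,x_2,x_3\colon[N]\to\mathbb{F}^k$. Suppose that for every $(a_1,a_2,a_3)\in\Omega$, each of the three tuples $x_i(a_i)$ is algebraic over the field generated by the other two. Then some subfield of transcendence degree $O_k(\log(1/\delta))$ over $\Q$ contains the coordinates of all three tuples for at least $\delta^{O_k(1)}N^2$ triples in $\Omega$.
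\item If $A\subset\mathrm{GL}_n(\mathbb{F})$ is finite and $|A\cdot A|\leq K|A|$ with $K\geq2$, then $A$ is covered by $K^{O_n(1)}$ left cosets of $\mathrm{GL}_n(\mathbb{F}')$ for some subfield $\mathbb{F}'$ of transcendence degree $O_n(\log K)$.
\end{enumerate}
\end{corollary}

In part (i), the algebraic relations need not be the same for different triples, and no bound on their degrees is assumed.

\begin{remark}
The dependence of the dimension on $\delta$ in Theorem~\ref{thm:main} has the right order. Take $P=[M]^d$ with $M$ large. Two distinct points that are congruent modulo $2$ have their midpoint in $P$, so we may take $\delta=2^{-d-1}$, while a hyperplane contains at most $|P|/M$ points. Tensoring with $\CC^k$ shows that dimension $\gg k\log(1/\delta)$ can be necessary. A union of about $1/\delta$ independent lines shows that some power of $\delta$ must be lost in the density, and the example $P=\mathbb{F}_3^n$ shows that the assumption on the characteristic cannot be dropped. We do not determine the best exponent of $\delta$, and our constants depend poorly on $k$.
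\end{remark}

\subsection*{Proof Ideas}
Our starting point is the appendix of \cite{MSZ}, where Freiman's lemma is proved in energy form by choosing a Euclidean structure adapted to the set. In the projective setting the appropriate choice is the position of Barthe \cite{Ba} and Forster \cite{Fo}, which was applied to related problems in \cite{DH,DSW2}. Second moments in this position give dimension bounds that are polynomial in $1/\delta$. To reach a logarithm, we measure instead how much information the subspaces reveal when observed in Gaussian noise.

We first choose a distribution on $\Omega$ that minimises a penalised sum of mutual informations. This is modelled on the $\tau$-functional of \cite{GGMT}. Minimality gives a strong data-processing inequality, of the type studied by Ahlswede and G\'acs \cite{AG}. Roughly, if $Y_1,Y_2$ are noisy observations of $a_1,a_2$ with total information $I$, then they are almost independent, and $a_3$ knows at most about $I/2$ about them.

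The linear relation pushes in the other direction. By the entropy power inequality, $a_3$ knows at least about $I/2$. We prove a stability version of this inequality, Theorem~\ref{thm:jump}, which holds for a suitably adapted noise covariance. It shows that near-equality forces the information to be almost proportional to the signal strength. We can therefore reduce $I$ by a constant factor by weakening the signal and discarding $O(I)$ dimensions. Since $I\ll\log(1/\delta)$ at the start, iterating discards only $O(\log(1/\delta))$ dimensions in total. What remains carries very little information, which is impossible if the subspaces are spread over many more dimensions than this.

The adapted covariance comes from a deterministic, averaged form of Eldan's stochastic localisation \cite{El}, viewed as a Gaussian channel as in \cite{EAM}. The stability argument starts from the proof of the entropy power inequality by Verd\'u and Guo \cite{VG}. Earlier results on entropy jumps and stability, such as \cite{BBN,JB,EM}, assume a Poincar\'e inequality or log-concavity. Neither is available here, and our two summands are not exactly independent.

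\subsection*{Organization}
In \S\ref{sec:prelim} we collect standard facts and state Theorem~\ref{thm:jump}. We deduce Theorem~\ref{thm:main} from it in \S\ref{sec:main}, and prove it in \S\ref{sec:jump}. The three corollaries are proved in \S\ref{sec:apps}.

\subsection*{Notation}
We write $X\ll_kY$ or $X=O_k(Y)$ if $|X|\leq C_kY$ for a constant depending only on $k$. Constants without a subscript are absolute. We put $[N]=\{1,\dots,N\}$. Entropy and mutual information are denoted by $\HH$ and $\II$, with natural logarithms. For matrices, $\preceq$ is the positive semidefinite order and $\n{\cdot}_{\rm op}$ is the operator norm.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be a random element of $\CC^{n\times k}$ taking finitely many values. Let $G$ be an independent $n\times k$ matrix whose entries are independent standard complex Gaussians, normalised so that $\E|G_{ij}|^2=1$. For an $n\times n$ matrix $S\succeq0$, the \emph{observation of $X$ at strength $S$} is $Y=S^{1/2}X+G$. We put
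\[I_X(S)=\II(X;Y)\qquad\text{and}\qquad \Sigma_X(S)=\E\,(X-\E[X|Y])(X-\E[X|Y])^*.\]
Both are continuous in $S$. We use the following standard facts, together with the conditional versions obtained by averaging them.

\begin{lemma}\label{lem:gauss}
With this notation, the following hold.
\begin{enumerate}[\rm(i)]
\item If $S\preceq S'$, then the observation at strength $S$ can be simulated from the observation at strength $S'$. Hence $I_X(S)\leq I_X(S')$ and $\Sigma_X(S)\succeq\Sigma_X(S')$. Similarly, if $\alpha\in\CC^{k\times k}$ and $\n{\alpha}_{\rm op}^2\leq\kappa$, then $S^{1/2}X\alpha+G$ can be simulated from the observation at strength $\kappa S$.
\item For every fixed matrix $x$, we have $I_X(S)\leq\E\tr\big((X-x)^*S(X-x)\big)$.
\item Along any $C^1$ path of positive definite matrices $S(t)$,
\[\frac{d}{dt}I_X(S(t))=\tr\big(S'(t)\Sigma_X(S(t))\big).\]
\end{enumerate}
\end{lemma}

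For (i), one multiplies the observation by a contraction and adds independent noise. Part (ii) follows by comparing the law of $Y$ with that of $S^{1/2}x+G$. Part (iii) is the identity of Guo, Shamai and Verd\'u \cite{GSV}, in the matrix form given in \cite{PV}. By (i), (iii) and continuity, $u\mapsto I_X(uS)$ is concave. Therefore
\begin{equation}\label{eq:concave}
I_X(uS)\geq uI_X(S)\qquad(0\leq u\leq1).
\end{equation}

The next lemma says that (ii) is almost sharp for a vector that is spread over many dimensions.

\begin{lemma}\label{lem:lower}
Let $x$ be a finitely supported random vector in $\CC^n$ with $|x|\leq1$ and $\E xx^*\preceq\sigma\,\Id$. Then, for every $\tau>0$,
\[I_x(\tau\,\Id)\geq\tau\,\E|x|^2-2\tau e^{2\tau}\sqrt\sigma .\]
\end{lemma}

\begin{proof}
We have $I_x(\tau\,\Id)=\tau\,\E|x|^2-D(Y\|G)$, where $D$ denotes relative entropy. Let $x'$ be an independent copy of $x$. Bounding relative entropy by the $\chi^2$-divergence gives
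\[D(Y\|G)\leq\E e^{2\tau\re\langle x,x'\rangle}-1\leq2\tau e^{2\tau}\,\E|\langle x,x'\rangle|.\]
Finally, $\E|\langle x,x'\rangle|^2\leq\sigma$.
\end{proof}

We need a one-sided version of the Barthe--Forster position for subspaces; compare \cite{DH}. Write $P_V$ for the orthogonal projection onto $V$.

\begin{lemma}\label{lem:forster}
Let $V$ be a finitely supported random subspace of $\CC^n$ and let $\sigma>0$. Suppose that $\E\dim(V\cap W)<\sigma\dim W$ for every non-zero subspace $W$. Then there is an invertible linear map $R$ with $\E P_{RV}\preceq\sigma\,\Id$.
\end{lemma}

\begin{proof}
Let $X$ be a matrix whose columns form a basis of $V$. We minimise
\[f(M)=\E\log\det(X^*MX)-\sigma\log\det M\]
over all $0\prec M\preceq\Id$. Take a minimising sequence, and write its terms as $\sum_je^{-t_j}u_ju_j^*$, where $(u_j)$ is an orthonormal basis and $t_1\geq\dots\geq t_n\geq t_{n+1}=0$. We may assume that the bases converge. Let $W_j$ be the span of the first $j$ vectors of the limiting basis.

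Put $V$ in echelon form with respect to this basis. This gives a set $J\subseteq[n]$ with $|J\cap[j]|=\dim(V\cap W_j)$ for all $j$, such that the minor of $X$ indexed by $J$ is non-zero. The same minor is eventually bounded away from zero along the sequence. The Cauchy--Binet formula now gives
\[f(M)\geq\sum_{j=1}^n(t_j-t_{j+1})\big(\sigma j-\E\dim(V\cap W_j)\big)-C,\]
with $C$ independent of the term of the sequence. Each of the second factors is positive, so $t_1$ stays bounded. Hence the minimum is attained, at $M$ say.

Put $R=M^{1/2}$. For a unit vector $v$ and small $u\geq0$, the matrix $R(\Id-uvv^*)R$ is admissible. Differentiating $f$ along it at $u=0$ gives $\sigma-\E\,v^*P_{RV}v\geq0$.
\end{proof}

To state our main analytic estimate, we need a weak notion of independence. A pair $(a_1,a_2)$ of finitely supported random variables is \emph{$(B,\eps)$-mixing} if
\begin{equation}\label{eq:mix}
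\E\langle\phi_1(a_1),\phi_2(a_2)\rangle\leq B\,\langle\E\phi_1(a_1),\E\phi_2(a_2)\rangle+\eps^2\big(\E|\phi_1(a_1)|^2\,\E|\phi_2(a_2)|^2\big)^{1/2}
\end{equation}
whenever $\phi_1,\phi_2$ take values in a real Hilbert space and $\langle\phi_1(a),\phi_2(b)\rangle\geq0$ for all $a,b$.

\begin{theorem}\label{thm:jump}
There are absolute constants $c,\eps_0>0$ with the following property. Let $0<\eps\leq\eps_0$, $B\geq1$ and $T>0$. Let $a_1,a_2,\theta$ be finitely supported random variables such that $(a_1,a_2)$ is $(B,\eps)$-mixing. For $i=1,2$, let $X_i\in\CC^{n\times k}$ be a function of $a_i$, and let $\alpha_i\in\CC^{k\times k}$ be a function of $\theta$, with
\begin{equation}\label{eq:alpha}
\alpha_1^*\alpha_1+\alpha_2^*\alpha_2=\Id\qquad\text{and}\qquad\n{\alpha_i-2^{-1/2}\Id}_{\rm op}\leq\eps.
\end{equation}
Then there are a matrix $S$ and an orthogonal projection $\Pi$, with $(T/4)\Pi\preceq S\preceq T\,\Id$, such that the following holds. Let $Y_1,Y_2$ be observations of $X_1,X_2$ at strength $S$, with independent noises, and put
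\begin{gather*}
X_0=X_1\alpha_1+X_2\alpha_2,\qquad Y_0=Y_1\alpha_1+Y_2\alpha_2,\qquad J=\II(a_2,\theta;Y_1)+\II(a_1,\theta;Y_2),\\
I=I_{X_1}(S)+I_{X_2}(S),\qquad\widetilde I=I_{X_1}(2S/3)+I_{X_2}(2S/3).
\end{gather*}
Then $\dim\ker\Pi\leq8kB\eps^{-2}I$, and
\begin{equation}\label{eq:jump}
\II(X_0;Y_0\mid\theta)\geq\tfrac12I+c\big(\tfrac32\widetilde I-I\big)-O(\eps I+\eps^{-1}J).
\end{equation}
\end{theorem}

The term $\frac12I$ is what the entropy power inequality gives for independent summands. The next term is non-negative by \eqref{eq:concave}, and it measures how far the information is from being proportional to the strength.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Throughout this section we take Theorem~\ref{thm:jump} for granted. The subspaces $V_i(a)$ are spanned by finitely many vectors, whose coordinates generate a field that embeds in $\CC$. Extending scalars preserves the dimension of every sum of these subspaces. We may therefore assume that they lie in $\CC^n$.

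We begin by choosing a distribution on $\Omega$. We write $\omega=(a_1,a_2,a_3)$ for a random triple.

\begin{lemma}\label{lem:extremal}
Let $L\geq1$ and $0<\eps\leq1$, and put $M=L+2+\eps$. There is a distribution $\mu$ on $\Omega$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Under $\mu$, every real function $g(a_1)$ of mean zero satisfies $\E\big(\E[g|a_2]\big)^2\leq(2/L)\,\E g^2$.
\item Let $E\subseteq\Omega$ have $\mu(E)=\beta>0$, and let $\omega$ have law $\mu(\,\cdot\,|E)$. Then
\begin{equation}\label{eq:size}
\II(a_1;a_3)+\II(a_2;a_3)+\eps\log\big(N^2/|E|\big)\leq M\log\frac{e}{\beta\delta}.
\end{equation}
Moreover, every random variable $Z$ jointly distributed with $\omega$ satisfies
\begin{equation}\label{eq:sdpi}
(L+1)\big(\II(a_1;Z)+\II(a_2;Z)\big)+2\,\II(a_3;Z)\leq M\,\II(\omega;Z)+M\log\frac e\beta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
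For a distribution $\nu$ on $\Omega$, define
\[\Psi(\nu)=L\,\II(a_1;a_2)+\II(a_1;a_3)+\II(a_2;a_3)+\eps\big(2\log N-\HH(\omega)\big).\]
All four terms are non-negative, since $|\Omega|\leq N^2$. As $\Omega$ is Latin, we have $\HH(a_i,a_j)=\HH(\omega)$ for $i\neq j$, and so
\[\Psi(\nu)=(L+1)\big(\HH(a_1)+\HH(a_2)\big)+2\HH(a_3)-M\HH(\omega)+2\eps\log N.\]
Let $\mu$ minimise $\Psi$. Comparison with the uniform distribution gives $\Psi(\mu)\leq M\log(1/\delta)$. If $\omega$ has law $\nu$ and $\nu_Z$ is its conditional law given $Z$, then
\begin{equation}\label{eq:cond}
\E\Psi(\nu_Z)=\Psi(\nu)+M\,\II(\omega;Z)-(L+1)\big(\II(a_1;Z)+\II(a_2;Z)\big)-2\,\II(a_3;Z),
\end{equation}
and the left-hand side is at least $\Psi(\mu)$.

For (i), apply \eqref{eq:cond} to $\mu$ and a random sign $Z$ with $\E[Z|\omega]=ug(a_1)$. As $u\to0$, we have
\[\II(\omega;Z)=\II(a_1;Z)=\tfrac12u^2\,\E g^2+o(u^2),\qquad\II(a_2;Z)=\tfrac12u^2\,\E(\E[g|a_2])^2+o(u^2).\]
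Hence $(L+1)\E(\E[g|a_2])^2\leq(1+\eps)\E g^2$.

For (ii), put $\nu=\mu(\,\cdot\,|E)$. Apply \eqref{eq:cond} to $\mu$ and the indicator of $E$, which has entropy at most $\beta\log(e/\beta)$. This gives
\[\beta\Psi(\nu)+(1-\beta)\Psi(\mu)\leq\Psi(\mu)+M\beta\log(e/\beta),\]
that is, $\Psi(\nu)\leq\Psi(\mu)+M\log(e/\beta)$. Now \eqref{eq:size} follows from $\HH(\omega)\leq\log|E|$, and \eqref{eq:sdpi} follows by applying \eqref{eq:cond} to $\nu$.
\end{proof}

Most of the work lies in finding a small subspace that meets many of the $V_i(a)$.

\begin{lemma}\label{lem:meet}
In the setting of Theorem~\ref{thm:main}, suppose that $\dim V_i(a_i)=k_i$ for all triples in $\Omega$, where $k_1\geq1$. Then there is a subspace $W$ of dimension $O_k(\log(1/\delta))$ that meets $V_1(a_1)$ or $V_2(a_2)$ non-trivially for at least $\delta^{O_k(1)}N^2$ triples in $\Omega$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
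At the cost of a factor $(k+1)^3$ in $\delta$, we may assume that the three dimensions are constant on $\Omega$. If they all vanish, we are done. Otherwise, permute the coordinates so that $k_1\geq1$, apply Lemma~\ref{lem:meet}, keep only the triples that it supplies, and pass to the quotient by $W$. Condition \eqref{eq:hyp} persists, and the sum of the three dimensions drops for every remaining triple.

The process ends after at most $3k$ rounds, and each round multiplies $\log(1/\delta)$ by $O_k(1)$. The kernel of the composite quotient map is the required subspace.
\end{proof}

The rest of this section proves Lemma~\ref{lem:meet}. We choose the parameters in the following order. First, $\eps>0$ is a sufficiently small absolute constant. Next, by compactness, choose $\beta=\beta(k)>0$ so that, for every $k'\leq k$, the set
\[\mathcal K=\{A\in\mathrm{GL}_{k'}(\CC):\n{A}_{\rm op}\leq10,\ \n{A^{-1}}_{\rm op}\leq10\}\]
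is covered by at most $1/(2\beta)$ sets of the form $\{A_0\Gamma:\n{\Gamma-\Id}_{\rm op}\leq\eps/10\}$ with $A_0\in\mathcal K$. Put $L=128(\beta\eps)^{-4}$, and let $\mu$ be given by Lemma~\ref{lem:extremal}. Finally, put
\[s=2+\log(1/\delta)\qquad\text{and}\qquad\sigma=\frac1{C_0s},\]
where $C_0$ is sufficiently large in terms of $k$.

Let $V$ be the random subspace $V_i(a_i)$, where $\omega\sim\mu$ and $i\in\{1,2\}$ is uniform and independent of $\omega$. Suppose that $\E\dim(V\cap W)\geq\sigma\dim W$ for some $W\neq0$. Then $\dim W\leq k/\sigma$, and the set $E$ of triples for which $W$ meets $V_1(a_1)$ or $V_2(a_2)$ non-trivially has $\mu(E)\geq\sigma/k$. By \eqref{eq:size}, we have $|E|\geq\delta^{O_k(1)}N^2$, which proves Lemma~\ref{lem:meet} in this case.

We may thus assume that there is no such $W$, and we shall reach a contradiction. \emph{The implied constants below do not depend on $C_0$.} Apply the linear map given by Lemma~\ref{lem:forster}, and let $X_i=X_i(a_i)\in\CC^{n\times k_i}$ have as its columns an orthonormal basis of $V_i(a_i)$. Then
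\begin{equation}\label{eq:spread}
\E_\mu X_iX_i^*\preceq2\sigma\,\Id\qquad(i=1,2).
\end{equation}

We first show that the linear relations are usually well conditioned.

\begin{lemma}\label{lem:angle}
For $i=1,2$, the $\mu$-probability that some unit vector of $V_i(a_i)$ lies within $1/10$ of $V_3(a_3)$ is at most $1/4$.
\end{lemma}

\begin{proof}
Suppose not. By pigeonholing over finite nets, we find a fixed unit vector $u\in\CC^{k_i}$, a fixed vector $u'\in\CC^{k_3}$ and a set $E$ with $\mu(E)\gg_k1$, such that $|X_iu-X_3u'|\leq1/5$ on $E$. Condition on $E$. Let $Y$ be the observation of $x=X_iu$ at strength $\tau\,\Id$, and put $I=\II(x;Y)$, so that $I=\II(a_i;Y)=\II(\omega;Y)$.

By \eqref{eq:sdpi}, we have $2\,\II(a_3;Y)\leq(1+\eps)I+O_k(1)$. By Lemma~\ref{lem:gauss}(ii),
\[I-\II(a_3;Y)=\II(\omega;Y\mid a_3)\leq\tau/25.\]
Together these give $I\leq\tau/10+O_k(1)$. On the other hand, Lemma~\ref{lem:lower} and \eqref{eq:spread} give $I\geq\tau-O_k(\tau e^{2\tau}\sqrt\sigma)$. This is a contradiction if we take first $\tau$ and then $C_0$ sufficiently large.
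\end{proof}

Hence, with probability at least $1/2$, we have $|v|/10\leq\dist(v,V_3(a_3))\leq|v|$ for all $v$ in $V_1(a_1)\cup V_2(a_2)$. For such a triple, $V_1(a_1)$ and $V_2(a_2)$ both inject into $\CC^n/V_3(a_3)$, and by \eqref{eq:hyp} they have the same image. It follows that $k_1=k_2$, and that there is a matrix $A\in\mathcal K$ for which the columns of $X_1+X_2A$ lie in $V_3(a_3)$.

By the choice of $\beta$, one matrix $A_0$ serves for a set $E_0$ of triples with $\mu(E_0)\geq\beta$. Replace $X_2$ by $X_2A_0$, which is still a function of $a_2$. On $E_0$ we now have
\begin{equation}\label{eq:relation}
X_1+X_2\Gamma=X_3\Gamma',\qquad\n{\Gamma-\Id}_{\rm op}\leq\eps/10,\qquad\n{\Gamma'}_{\rm op}\leq21,
\end{equation}
for some matrices $\Gamma,\Gamma'$ that depend on $\omega$.

\begin{lemma}\label{lem:prune}
There is a set $E\subseteq E_0$ with $\mu(E)\geq\beta/2$ such that $(a_1,a_2)$ is $(32\beta^{-3},\eps)$-mixing under $\nu=\mu(\,\cdot\,|E)$.
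\end{lemma}

\begin{proof}
Start with $E_0$. Whenever the remaining triples with $a_i=a$, for some $i\in\{1,2\}$ and $a\in[N]$, have positive mass less than $(\beta/4)\mu(a_i=a)$, delete them all. The total mass deleted is at most $\beta/2$. Let $E$ be the set that remains. Then $\mu(a_i=a)\leq(4/\beta)\nu(a_i=a)$ whenever the right-hand side is positive.

Let $\phi_1,\phi_2$ be as in \eqref{eq:mix}. We may take them to vanish outside the supports of the marginals of $\nu$. Using the positivity of $\langle\phi_1,\phi_2\rangle$, and applying Lemma~\ref{lem:extremal}(i) to each coordinate, we obtain
\begin{align*}
\E_\nu\langle\phi_1,\phi_2\rangle&\leq\frac2\beta\,\E_\mu\langle\phi_1,\phi_2\rangle
\leq\frac2\beta\Big(\langle\E_\mu\phi_1,\E_\mu\phi_2\rangle+\sqrt{2/L}\,\big(\E_\mu|\phi_1|^2\,\E_\mu|\phi_2|^2\big)^{1/2}\Big)\\
&\leq\frac{32}{\beta^3}\langle\E_\nu\phi_1,\E_\nu\phi_2\rangle+\frac{8\sqrt{2/L}}{\beta^2}\big(\E_\nu|\phi_1|^2\,\E_\nu|\phi_2|^2\big)^{1/2}.
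\end{align*}
The last coefficient equals $\eps^2$ by the choice of $L$.
\end{proof}

From now on $\omega$ has law $\nu$. For an orthogonal projection $P$ and $T>0$, put
\[F(P,T)=I_{X_1}(TP)+I_{X_2}(TP).\]
The following lemma is the step that we iterate.

\begin{lemma}\label{lem:step}
For every orthogonal projection $P$ and every $T\geq2$, there are an orthogonal projection $P'\preceq P$ and a number $0\leq I\leq F(P,T)$ such that
\[I\ll_ks+\log T,\qquad\rank P-\rank P'\ll_kI,\qquad F(P',T/6)\leq0.7I+O_k(\log T).\]
\end{lemma}

\begin{proof}
Round the pair $(\Gamma,\Gamma')$ in \eqref{eq:relation} to a pair $\theta=(\Gamma_0,\Gamma_0')$ that takes $T^{O_k(1)}$ values. We can do this so that $\n{\Gamma_0-\Id}_{\rm op}\leq\eps/10$, and so that $X_1+X_2\Gamma_0-X_3\Gamma_0'$ has Hilbert--Schmidt norm at most $T^{-1/2}$. Then $\HH(\theta)\ll_k\log T$, and the matrices
\[\alpha_1=(\Id+\Gamma_0^*\Gamma_0)^{-1/2}\qquad\text{and}\qquad\alpha_2=\Gamma_0\alpha_1\]
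satisfy \eqref{eq:alpha}. Apply Theorem~\ref{thm:jump} to $PX_1$ and $PX_2$, inside the range of $P$. We adopt its notation and take $P'=\Pi$. Then $\rank P-\rank P'\ll_kI$, and Lemma~\ref{lem:gauss}(i) gives $I\leq F(P,T)$ and $F(P',T/6)\leq\widetilde I$.

Put $I_0=\II(X_0;Y_0\mid\theta)=\II(\omega;Y_0\mid\theta)$. Taking $Z=Y_1$ in \eqref{eq:sdpi}, and noting that $\II(\omega;Y_1)=\II(a_1;Y_1)$, we get
\[\II(a_2;Y_1)\leq(2/L)\,\II(a_1;Y_1)+O_k(1).\]
The same holds with the indices exchanged, and so $J\leq2I/L+O_k(\log T)$. Since $L\geq\eps^{-2}$, inequality \eqref{eq:jump} becomes
\begin{equation}\label{eq:I0lower}
I_0\geq\tfrac12I+c\big(\tfrac32\widetilde I-I\big)-O(\eps I)-O_k(\log T).
\end{equation}

We now bound $I_0$ from above in two ways. The matrix $X_0$ is within $T^{-1/2}$ of a function of $(a_3,\theta)$, and $S\preceq T\,\Id$. Hence Lemma~\ref{lem:gauss}(ii) gives
\begin{equation}\label{eq:known}
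\II(\omega;Y_0\mid a_3,\theta)\leq1.
\end{equation}

For the first bound, take $Z=(Y_1,Y_2)$. Then $\II(\omega;Z)\leq I\leq\II(a_1;Z)+\II(a_2;Z)$, so \eqref{eq:sdpi} gives $2\,\II(a_3;Z)\leq(1+\eps)I+O_k(1)$. By \eqref{eq:known},
\[I_0\leq\II(a_3;Y_0\mid\theta)+1\leq\II(a_3;Z)+\HH(\theta)+1\leq\tfrac12(1+\eps)I+O_k(\log T).\]
Compare this with \eqref{eq:I0lower}. If $\eps$ is small enough, we get $\frac32\widetilde I-I\leq I/20+O_k(\log T)$, that is,
\begin{equation}\label{eq:decay}
\widetilde I\leq0.7I+O_k(\log T).
\end{equation}

For the second bound, write $I_0=\II(a_1;Y_0\mid\theta)+\II(\omega;Y_0\mid a_1,\theta)$. By \eqref{eq:known} and \eqref{eq:size}, the first term is at most
\[\II(a_1;a_3\mid\theta)+1\leq\II(a_1;a_3)+\HH(\theta)+1\ll_ks+\log T.\]
Given $(a_1,\theta)$, the variable $Y_0$ is a known translate of an observation of $PX_2\alpha_2$. Since $\n{\alpha_2}_{\rm op}^2\leq2/3$, Lemma~\ref{lem:gauss}(i) shows that the second term is at most $I_{PX_2}(2S/3)$. Averaging this bound with the one obtained by exchanging the indices, and using \eqref{eq:decay}, we find that
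\[I_0\leq\tfrac12\widetilde I+O_k(s+\log T)\leq0.35I+O_k(s+\log T).\]
But \eqref{eq:I0lower} and \eqref{eq:concave} give $I_0\geq0.45I-O_k(\log T)$. Therefore $I\ll_ks+\log T$.
\end{proof}

\begin{proof}[Completion of the proof of Lemma~\ref{lem:meet}]
Let $\tau\geq2$ be a constant to be chosen; the implied constants do not depend on it. Put $m=\lceil4\log s\rceil$ and $T_j=6^{m-j}\tau$. Starting from $P_0=\Id$, apply Lemma~\ref{lem:step} to $(P_j,T_j)$ for $0\leq j<m$, and call the output $P_{j+1}$ and $I^{(j)}$. Then
\[I^{(0)}\ll_ks+\log T_0,\qquad I^{(j)}\leq F(P_j,T_j),\qquad F(P_{j+1},T_{j+1})\leq0.7I^{(j)}+O_k(\log T_j).\]
Since $0.7^m\leq1/s$ and $m^2\ll s$, it follows that
\begin{gather}
F(P_m,\tau)\ll_k0.7^m(s+\log T_0)+\sum_{i=1}^m0.7^i(i+\log\tau)\ll_k\log\tau,\label{eq:final}\\
\dim\ker P_m\ll_k\sum_{j<m}I^{(j)}\ll_ks+m\log T_0\ll s\log\tau.\notag
\end{gather}

Let $x$ be the first column of $P_mX_1$. By \eqref{eq:spread} and $\mu(E)\geq\beta/2$, we have $\E_\nu xx^*\preceq(4\sigma/\beta)\Id$ and $\E_\nu|x|^2\geq1-(4\sigma/\beta)\dim\ker P_m$. Lemma~\ref{lem:lower} therefore gives
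\[F(P_m,\tau)\geq I_x(\tau\,\Id)\geq\tau-O_k\big(\sigma s\,\tau\log\tau+\tau e^{2\tau}\sqrt\sigma\big).\]
Choose $\tau=\tau(k)$ so large that \eqref{eq:final} gives $F(P_m,\tau)\leq\tau/2$. Since $\sigma s=1/C_0$, we reach a contradiction once $C_0$ is large enough.
\end{proof}

\section{An entropy jump for Gaussian channels}\label{sec:jump}

In this section we prove Theorem~\ref{thm:jump}. We construct a path of strengths that ends at $S$, prove a differential form of \eqref{eq:jump} along the path, and integrate it.

Put $\lambda=\eps^2/(2kB)$. Let $S(t)$, for $0\leq t\leq\lambda$, solve
\[S(0)=0,\qquad S'(t)=Q(t):=\big(\Sigma_{X_1}(S(t))+(\lambda/T)\Id\big)^{-1}.\]
The right-hand side is continuous, bounded and positive definite, so a solution exists by Peano's theorem, and it is increasing. By Lemma~\ref{lem:gauss}(i), $Q(t)$ is increasing as well. Thus
\begin{equation}\label{eq:flow}
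\Sigma_{X_1}(S(t))\preceq Q(t)^{-1}\qquad\text{and}\qquad S(t)\preceq tQ(t)\preceq T\,\Id.
\end{equation}

We take $S(\lambda)$ as the matrix in the theorem. Let $\Pi$ be the spectral projection of $\Sigma_{X_1}(S(\lambda/2))$ for the eigenvalues that are at most $\lambda/T$. Then
\[S(\lambda)\succeq(\lambda/2)Q(\lambda/2)\succeq(T/4)\Pi.\]
For $t\leq\lambda/2$, the matrix $\Sigma_{X_1}(S(t))$ has at least $\dim\ker\Pi$ eigenvalues greater than $\lambda/T$, and each of them contributes at least $1/2$ to $\tr(Q(t)\Sigma_{X_1}(S(t)))$. By Lemma~\ref{lem:gauss}(iii), we get $I\geq(\lambda/4)\dim\ker\Pi$. This is the first assertion of the theorem.

Now fix $t\in(0,\lambda]$ and omit it from the notation. For a random $n\times k$ matrix $U$, write $\n{U}^2=\E\tr(U^*QU)$. Conditional expectations are orthogonal projections for this norm. Multiplication on the right by a matrix $\alpha$ increases the norm by a factor of at most $\n{\alpha}_{\rm op}$.

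In this section $\omega=(a_1,a_2,\theta)$. Let $Y_i=S^{1/2}X_i+G_i$ for $i=1,2$. By \eqref{eq:alpha}, the matrix $G_0=G_1\alpha_1+G_2\alpha_2$ is standard Gaussian and independent of $\omega$, and $Y_0=S^{1/2}X_0+G_0$. Put $\xi_1=(a_2,\theta)$ and $\xi_2=(a_1,\theta)$, and define
\[m_i=\E[X_i|Y_i],\qquad\overline m_i=\E[X_i|Y_i,\xi_i],\qquad v_i=\n{X_i-m_i}^2,\qquad j_i=\n{\overline m_i-m_i}^2.\]
Note that $\n{X_i-\overline m_i}^2=v_i-j_i$. Define $\widetilde v_i$ and $\widetilde j_i$ in the same way for observations at strength $2S/3$, keeping the same norm. Finally, put
\begin{gather*}
v=v_1+v_2,\qquad\widetilde v=\widetilde v_1+\widetilde v_2,\qquad j=j_1+j_2+\widetilde j_1+\widetilde j_2,\\
m_0=\E[X_0|Y_0,\theta],\qquad v_0=\n{X_0-m_0}^2,\qquad m=m_1\alpha_1+m_2\alpha_2,\qquad D=\n{m-m_0}^2.
\end{gather*}

The quantity $D$ measures the failure of the conditional means to be additive. Our first lemma shows that this failure produces a gain in the entropy power inequality.

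\begin{lemma}\label{lem:epi}
We have $v_0\geq\frac12v+\frac12D-O(\eps v+\eps^{-1}j)$.
\end{lemma}

\begin{proof}
Let $\widehat m=\E[X_0|Y_1,Y_2,\theta]$. Since $G_2$ is independent of everything else, we have $\overline m_1=\E[X_1|Y_1,\xi_1,G_2]$. Also, $(Y_1,Y_2,\theta)$ is a function of $(Y_1,\xi_1,G_2)$. Hence $\E[X_1|Y_1,Y_2,\theta]-m_1$ is a conditional expectation of $\overline m_1-m_1$. The same holds for the other index, and therefore $\n{\widehat m-m}^2\ll j$. By orthogonality,
\[v_0=\n{X_0-\widehat m}^2+\n{\widehat m-m_0}^2\geq\n{X_0-m}^2+\tfrac12D-O(j).\]

We now expand the norm of $X_0-m=(X_1-m_1)\alpha_1+(X_2-m_2)\alpha_2$. By \eqref{eq:alpha}, the two square terms contribute $(\frac12+O(\eps))v$. In the cross term we may condition on $(Y_1,\xi_1,G_2)$, which replaces $X_1-m_1$ by $\overline m_1-m_1$. The cross term is thus $O(\sqrt{jv})=O(\eps v+\eps^{-1}j)$.
\end{proof}

We must show that $D$ is large whenever $\widetilde v-v$ is large. To do so, we study how $m_i$ depends on the noise. Write
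\[m_i=f_i+h_i,\qquad\text{where }f_i=\E[m_i|a_i].\]
Since $X_i$ is itself a function of $a_i$, we have $\n{h_i}^2\leq v_i$. For fixed $a_i$, decompose the function $h_i$ of $G_i$ as $\ell_i(G_i)+r_i$. Here $\ell_i=\ell_i^{a_i}$ is a real-linear map, and $r_i$ is the sum of the Hermite components of degree at least two. We give the space of real-linear maps the inner product
\[\langle\ell,\ell'\rangle=\E_G\re\tr\big(\ell(G)^*Q\,\ell'(G)\big),\]
so that $\n{h_i}^2=\E|\ell_i|^2+\n{r_i}^2$.

The path $S(t)$ was chosen so that the two linear parts are almost orthogonal.

\begin{lemma}\label{lem:linear}
We have $\E|\langle\ell_1,\ell_2\rangle|\leq2\eps v$.
\end{lemma}

\begin{proof}
Given $Y_i=y$, the probability that $X_i=x$ is proportional to
\[\Pr[X_i=x]\exp\big(2\re\tr(x^*S^{1/2}y)-\tr(x^*Sx)\big).\]
Let $X_i'$ be a fresh sample from this conditional law, and put $z_i=X_i'-m_i$. Then $\E z_iz_i^*=\Sigma_i:=\Sigma_{X_i}(S)$. By Gaussian integration by parts, $\ell_i$ is the expectation, given $a_i$, of the derivative of $m_i$ with respect to $Y_i$. Differentiating the formula above, we get
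\[\ell_i(g)=2\,\E\big[z_i\re\tr(z_i^*S^{1/2}g)\,\big|\,a_i\big].\]

Let $\E'$ denote expectation when $(a_1,z_1)$ and $(a_2,z_2)$ are sampled independently, each from its own law. For fixed matrices $u,u'$, we have $\E_G[\re\tr(u^*G)\re\tr(u'^*G)]=\frac12\re\tr(u^*u')$. Hence
\[\langle\ell_1,\ell_2\rangle=2\,\E'\big[\re\tr(z_1^*Qz_2)\re\tr(z_1^*Sz_2)\,\big|\,a_1,a_2\big].\]
For Hermitian $H$, Cauchy's inequality gives $\E'|\tr(z_1^*Hz_2)|^2\leq k\tr(H\Sigma_1H\Sigma_2)$. By \eqref{eq:flow}, we have $Q\Sigma_1Q\preceq Q$ and $S\Sigma_1S\preceq SQ^{-1}S\preceq t^2Q$. Since $\tr(Q\Sigma_2)=v_2$, another application of Cauchy's inequality yields
\begin{equation}\label{eq:indep}
\E'|\langle\ell_1,\ell_2\rangle|\leq2ktv_2\leq\eps^2v/B.
\end{equation}

To pass to the true joint law of $(a_1,a_2)$, put $\phi_i=\ell_i\otimes\ell_i/|\ell_i|$, with $\phi_i=0$ if $\ell_i=0$. Then $|\phi_i|=|\ell_i|$, and
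\[0\leq\langle\phi_1,\phi_2\rangle\leq|\langle\ell_1,\ell_2\rangle|,\qquad\langle\ell_1,\ell_2\rangle^2=|\ell_1||\ell_2|\langle\phi_1,\phi_2\rangle.\]
By \eqref{eq:mix} and \eqref{eq:indep}, we have $\E\langle\phi_1,\phi_2\rangle\leq2\eps^2v$. Consequently,
\[\big(\E|\langle\ell_1,\ell_2\rangle|\big)^2\leq\E\big(|\ell_1||\ell_2|\big)\,\E\langle\phi_1,\phi_2\rangle\leq2\eps^2v^2.\qedhere\]
\end{proof}

It follows that if the conditional means are nearly additive, then they hardly depend on the noise.

\begin{lemma}\label{lem:noise}
We have $\n{h_1}^2+\n{h_2}^2\ll D+\eps v$.
\end{lemma}

\begin{proof}
Put $h=h_1\alpha_1+h_2\alpha_2$ and $H=\n{h_1}^2+\n{h_2}^2$, so that $H\leq v$. Both $m_0$ and $m-h$ are functions of $(\omega,G_0)$. Therefore
\[D\geq\n{h}^2-\n{\E[h|\omega,G_0]}^2.\]
Given $\omega$, the variables $h_1$ and $h_2$ are independent and have mean zero. Hence $\n{h}^2=(\frac12+O(\eps))H$.

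Given $\omega$, the pair $(G_i,G_0)$ is jointly Gaussian, with $\E[G_i|\omega,G_0]=G_0\alpha_i^*$. Conditioning on $G_0$ therefore maps the Hermite polynomials of degree $q$ in $G_i$ to those of degree $q$ in $G_0$, with operator norm at most $\n{\alpha_i}_{\rm op}^q$; see \cite[Chapter~4]{Ja}. So the part of $\E[h|\omega,G_0]$ of degree at least two has squared norm at most
\[(2^{-1/2}+\eps)^6\big(\n{r_1}+\n{r_2}\big)^2\leq\big(\tfrac14+O(\eps)\big)\big(\n{r_1}^2+\n{r_2}^2\big).\]
The part of degree one is $\sum_i\ell_i(G_0\alpha_i^*)\alpha_i$. By \eqref{eq:alpha}, it differs from $\frac12(\ell_1+\ell_2)(G_0)$ by $O(\eps\sqrt H)$ in norm. By Lemma~\ref{lem:linear}, its squared norm is $\frac14(\E|\ell_1|^2+\E|\ell_2|^2)+O(\eps v)$. Altogether, we obtain $D\geq\frac12H-\frac14H-O(\eps v)$.
\end{proof}

We can now use the estimate of the sum to estimate each summand from a weaker signal.

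\begin{lemma}\label{lem:plateau}
We have $\widetilde v-v\ll D+\eps v+j$.
\end{lemma}

\begin{proof}
Consider $\psi=(m_0-f_2\alpha_2)\alpha_1^{-1}$, which is a function of $(Y_0,\xi_1)$. We have
\[m_1-\psi=(m-m_0-h_2\alpha_2)\alpha_1^{-1},\]
so Lemma~\ref{lem:noise} gives $\n{m_1-\psi}^2\ll D+\eps v$. As $\psi$ is also a function of $(Y_1,\xi_1,G_2)$, orthogonality gives
\[\n{X_1-\psi}^2=\n{X_1-\overline m_1}^2+\n{\overline m_1-\psi}^2\leq v_1+O(D+\eps v+j).\]

Given $\xi_1$, knowing $Y_0$ is equivalent to knowing $S^{1/2}X_1\alpha_1+G_0$. Since $\n{\alpha_1}_{\rm op}^2\leq2/3$, the latter can be simulated from the observation of $X_1$ at strength $2S/3$. Thus $\psi$ is no better than the best estimate of $X_1$ from that observation and $\xi_1$, that is,
\[\n{X_1-\psi}^2\geq\widetilde v_1-\widetilde j_1.\]
Combine the last two displays, and add the same inequality for the other index.
\end{proof}

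\begin{proof}[Proof of Theorem~\ref{thm:jump}]
By Lemmas~\ref{lem:epi} and~\ref{lem:plateau}, there is an absolute constant $c>0$ such that
\[v_0\geq\tfrac12v+c(\widetilde v-v)-O(\eps v+\eps^{-1}j)\]
for all $0<t\leq\lambda$. We integrate this over $t$. By Lemma~\ref{lem:gauss}(iii), the integrals of $v_0$, $v$ and $\widetilde v$ are $\II(X_0;Y_0\mid\theta)$, $I$ and $\frac32\widetilde I$ respectively, all evaluated at $S(\lambda)$.

Since $\II(\xi_i;Y_i)=\II(X_i;Y_i)-\II(X_i;Y_i\mid\xi_i)$, the integral of $j_1+j_2$ is $J$. In the same way, the integral of $\widetilde j_1+\widetilde j_2$ is $\frac32$ times the analogue of $J$ at strength $2S(\lambda)/3$. This is at most $\frac32J$ by Lemma~\ref{lem:gauss}(i), and \eqref{eq:jump} follows.
\end{proof}

\section{Collinear triples, directions, and algebraic dependence}\label{sec:apps}

We represent a point $p\in\CC^n$ by the line spanned by $(p,1)$ in $\CC^{n+1}$, and a direction $d$ by the line spanned by $(d,0)$. Three distinct collinear points then satisfy \eqref{eq:hyp}, as do two distinct points together with the direction between them.

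As in \cite{BDWY}, we use the classical fact that every finite set with at least three elements carries a Latin square $\circ$ with $p\circ p=p$ for all $p$. Given a finite point set $P$, choose such a square on the points of each special line. Let $\Omega(P)$ consist of the triples $(p,q,p\circ q)$, where $p\neq q$ lie on a special line. This system is Latin, and each of its triples consists of three distinct collinear points.

\begin{proof}[Proof of Corollary~\ref{cor:sg}]
A point is the first coordinate of at most $N$ triples of $\Omega(P)$. So part (i) follows by applying Theorem~\ref{thm:main} to $\Omega(P)$.

For (ii), we choose flats one at a time. As long as at least $\delta N/2$ points are uncovered, at least $\delta^2N^2/2$ triples have an uncovered first coordinate. Applied to these triples, Theorem~\ref{thm:main} gives a flat of dimension $O(\log(1/\delta))$ that covers $\delta^{O(1)}N$ new points. After $\delta^{-O(1)}$ steps, fewer than $\delta N/2$ points are uncovered.

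Let $p$ be one of them. It is the first coordinate of at least $\delta N$ triples, and these triples have distinct second coordinates and distinct third coordinates. Hence, in one of them, both of the other points are covered. Thus $p$ lies in the affine span of two of the chosen flats, and adding all such spans completes the cover.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dir}]
Put $N=|A|$. We may assume that $N\geq100K$, since otherwise single points give the required cover. Build $S$ greedily, each time adding a point from which at least $N/2$ new directions to points of $A$ are seen. If $S$ reaches size $K$, we are done. Otherwise there is a set $\mathcal D$ of at most $KN$ directions such that every $x\in A$ sees fewer than $N/2$ directions outside $\mathcal D$.

We claim that every $A'\subseteq A$ with $|A'|\geq N/10$ has at least $K^{-O(1)}N$ points in a flat of dimension $O(\log K)$. For each $x\in A'$, there are at least $N/2-1\geq2N/5$ points $y\in A\setminus\{x\}$ such that the line $xy$ is special or has its direction in $\mathcal D$. This gives at least $N^2/25$ pairs $(x,y)$. If at least half of them lie on special lines, apply Theorem~\ref{thm:main} to the corresponding triples of $\Omega(A)$. Otherwise, apply it to the triples $(x,y,d)$ in which $xy$ is not special and has direction $d\in\mathcal D$. These form a Latin system with at most $KN$ labels in each coordinate, so we may take $\delta=1/(50K^2)$. The claim follows in both cases.

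By the claim, there are $m\leq K^{O(1)}$ flats $F_1,\dots,F_m$ of dimension $O(\log K)$ that cover at least $9N/10$ points of $A$. Let $x$ be an uncovered point. If $x$ is collinear with two covered points, then it lies in the affine span of some $F_i\cup F_j$.

If not, then $x$ sees at least $9N/10$ distinct directions to covered points, and at least $2N/5$ of them belong to $\mathcal D$. Hence, for some $i$, the affine span of $F_i\cup\{x\}$ equals $F_i+\CC d$ for at least $2N/(5m)$ directions $d\in\mathcal D$. For each $i$, at most $5mK/2$ flats arise from so many directions. In all cases, $x$ lies in one of $K^{O(1)}$ further flats of dimension $O(\log K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
In characteristic zero, the transcendence degree of $\Q(y_1,\dots,y_r)$ equals the dimension of the $\mathbb{F}$-span of $dy_1,\dots,dy_r$ in the space of K\"ahler differentials of $\mathbb{F}$ over $\Q$; see \cite[Theorem~16.14]{Ei}. Let $V_i(a)$ be the span of the differentials of the coordinates of $x_i(a)$. The hypothesis of (i) then becomes \eqref{eq:hyp}, and Theorem~\ref{thm:main} gives the conclusion.

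For (ii), apply (i) to the triples $(a,b,ab)$ with $a,b\in A$, taking $k=n^2$, $N=|A\cdot A|$ and $\delta=K^{-2}$. We obtain a subfield $\mathbb{F}'$ of transcendence degree $O_n(\log K)$ such that $A'=A\cap\mathrm{GL}_n(\mathbb{F}')$ has at least $K^{-O_n(1)}|A|$ elements. The sets $aA'$, for elements $a\in A$ in distinct left cosets of $\mathrm{GL}_n(\mathbb{F}')$, are disjoint subsets of $A\cdot A$. Hence $A$ meets at most $K|A|/|A'|\leq K^{O_n(1)}$ such cosets.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R.~Ahlswede and P.~G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. \textbf{4} (1976), 925--939.

\bibitem{AP} N.~Alon and R.~Pinchasi, \emph{Distinct directions and distinct distances in $\R^d$}, arXiv:2508.08870.

\bibitem{BBN} K.~Ball, F.~Barthe and A.~Naor, \emph{Entropy jumps in the presence of a spectral gap}, Duke Math. J. \textbf{119} (2003), 41--63.

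\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. 43rd STOC (2011); arXiv:1009.4375.

\bibitem{Ba} F.~Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. \textbf{134} (1998), 335--361.

\bibitem{DGOS} Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi, \emph{Rank bounds for design matrices with block entries and geometric applications}, Discrete Anal. (2018), Paper No.~5.

\bibitem{DH} Z.~Dvir and G.~Hu, \emph{Sylvester--Gallai for arrangements of subspaces}, Discrete Comput. Geom. \textbf{56} (2016); arXiv:1412.0795.

\bibitem{DSW} Z.~Dvir, S.~Saraf and A.~Wigderson, \emph{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma \textbf{2} (2014); arXiv:1211.0330.

\bibitem{DSW2} Z.~Dvir, S.~Saraf and A.~Wigderson, \emph{Superquadratic lower bound for 3-query locally correctable codes over the reals}, Theory Comput. \textbf{13} (2017).

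\bibitem{Ei} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem{EAM} A.~El Alaoui and A.~Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inform. Theory \textbf{68} (2022).

\bibitem{El} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{EM} R.~Eldan and D.~Mikulincer, \emph{Stability of the Shannon--Stam inequality via the F\"ollmer process}, Probab. Theory Related Fields \textbf{177} (2020), 891--922.

\bibitem{Fo} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.

\bibitem{GGMT} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

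\bibitem{GMT} B.~Green, F.~Manners and T.~Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025).

\bibitem{GSV} D.~Guo, S.~Shamai and S.~Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory \textbf{51} (2005), 1261--1282.

\bibitem{Ja} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{JB} O.~Johnson and A.~Barron, \emph{Fisher information inequalities and the central limit theorem}, Probab. Theory Related Fields \textbf{129} (2004), 391--409.

\bibitem{MSZ} A.~Mudgal, C.~Schildkraut and D.~Zakharov, \emph{Additive energy, Freiman's lemma, and an edge-isoperimetric problem on the boolean cube}, arXiv:2611.04644.

\bibitem{PV} D.~P. Palomar and S.~Verd\'u, \emph{Gradient of mutual information in linear vector Gaussian channels}, IEEE Trans. Inform. Theory \textbf{52} (2006), 141--154.

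\bibitem{VG} S.~Verd\'u and D.~Guo, \emph{A simple proof of the entropy-power inequality}, IEEE Trans. Inform. Theory \textbf{52} (2006), 2165--2166.

\end{thebibliography}

\end{document}
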